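\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\pmset}{\{\pm1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Toe}{\mathsf T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\co}[1]{\|#1\|_{\mathrm{co}}}
\newcommand{\inn}[1]{\langle #1\rangle}
\newcommand{\Accept}{\mathsf{Accept}}
\newcommand{\Reject}{\mathsf{Reject}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
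\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\im}{im}

\title{Near-Optimal Testing of Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Halfspaces can be tested with $\poly(1/\eps)$ queries, regardless of the dimension. For polynomial threshold functions (PTFs) of degree two or more, no dimension-free tester was known, and even for halfspaces the correct power of $1/\eps$ was open.

We prove that for every fixed $d$, degree-$d$ PTFs can be tested with $(1/\eps)\cdot\polylog(1/\eps)$ queries, both under the uniform distribution on $\pmset^n$ and under the standard Gaussian. This matches the $\Omega(1/\eps)$ lower bound up to the polylogarithmic factor. The tester is non-adaptive and has one-sided error. Its correctness follows from a structural theorem: if a function is $\eps$-far from degree-$d$ PTFs, then randomly merging its variables into $\polylog(1/\eps)$ variables leaves it $\eps/\polylog(1/\eps)$-far.
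\end{abstract}

\textbf{AI Methodology:} The results, proofs and text of this paper were produced by an AI system.

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

When two classes of points cannot be separated by a hyperplane, the usual next attempt is to separate them by a polynomial of low degree. The resulting classifier is a \emph{polynomial threshold function}. In degree $d$ it has about $n^d$ parameters, so it is expensive to learn. This paper asks how many labels are needed just to find out whether such a classifier exists, and shows that the answer does not depend on $n$.

Let us make the question precise. A \emph{degree-$d$ PTF} is a function $h(x)=\sign(p(x))$, where $p$ is a real polynomial of degree at most $d$ and $\sign(0)=1$. The domain is $\pmset^n$ with the uniform distribution or, when we say so, $\R^n$ with the standard Gaussian distribution. For a (Borel) function $f$ with values in $\pmset$, put
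\[
\dist_d(f):=\inf_h \Prob_x[f(x)\ne h(x)],
\]
where $h$ ranges over degree-$d$ PTFs.

\begin{definition}[PTF Testers]
A \emph{degree-$d$ PTF tester} receives $\eps\in(0,1)$ and query access to $f$, and satisfies the following with probability at least $3/4$:
\begin{description}
\item (Completeness) It accepts when $f$ is a degree-$d$ PTF.
\item (Soundness) It rejects when $\dist_d(f)>\eps$.
\end{description}
It has \emph{one-sided error} if completeness holds with probability $1$, and is \emph{non-adaptive} if it chooses all its queries in advance.
\end{definition}

For $d=1$, Matulef, O'Donnell, Rubinfeld and Servedio \cite{MORS10} gave testers with $\poly(1/\eps)$ queries on both domains. Their Gaussian tester makes $O(\eps^{-12})$ queries, and their tester for the cube is built on top of the same ideas. Mossel and Neeman \cite{MN15} later found a simpler $\poly(1/\eps)$-query Gaussian tester. These algorithms estimate a statistic for which halfspaces are extremal, such as level-one Fourier weight or noise stability. They have two-sided error, and their cost is polynomially larger than the general $\Omega(1/\eps)$ lower bound \cite{BG22,Fis24}.

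For $d\ge2$ the question goes back to the same work (see also the survey \cite{MORS10b}), and to our knowledge no tester with query complexity independent of $n$ has appeared on either domain. A PTF is robustly determined by its low-degree Fourier coefficients \cite{DK19}, but there are $\Theta(n^d)$ of them. Testing by learning \cite{GGR98} costs $O(n^d)$ queries for constant $\eps$, and for distribution-free sample-based testers this is nearly optimal \cite{BFH21}. The general methods for dimension-free testing require the functions in the class to be close to functions of a few variables \cite{DLM07,BH26} or of a few linear forms \cite{DMN21}. The sign of a generic quadratic form is neither.

\subsection{Results}

Our main theorem settles the query complexity in every fixed degree, up to logarithms.

\begin{theorem}[Query Upper Bound]\label{thm:main}
For every $d\ge1$ there is a non-adaptive degree-$d$ PTF tester over $\pmset^n$, with one-sided error, that makes
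\[
\frac1\eps\cdot\Big(2+\log\frac1\eps\Big)^{O_d(1)}
\]
queries and runs in time $n\cdot\poly(1/\eps)$.
\end{theorem}

Every nonempty property from which some input is $\Omega(1)$-far requires $\Omega(1/\eps)$ queries once the input length is large compared with $1/\eps$, even with adaptivity and two-sided error \cite{Fis24}. By counting, most functions are $1/4$-far from degree-$d$ PTFs when $n$ is large. So the query complexity is $\widetilde\Theta(1/\eps)$. The upper bound is new already for halfspaces, and it carries over to Gaussian space.

\begin{theorem}[Query Upper Bound for Gaussians]\label{thm:gauss}
For every $d\ge1$ there is a non-adaptive degree-$d$ PTF tester over $\mathcal N(0,I_n)$, with one-sided error and the query complexity of Theorem~\ref{thm:main}.
\end{theorem}

Both testers look at $f$ only on a cube of very small dimension.

\begin{definition}[Random Minor]
Choose $\pi\colon[n]\to[k]$ and $s\in\pmset^n$ uniformly and independently. The \emph{random $k$-minor} of $g\colon\pmset^n\to\R$ is the function on $\pmset^k$ given by
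\[
g^\flat(z):=g(s_1z_{\pi(1)},\dots,s_nz_{\pi(n)}).
\]
\end{definition}

Every minor of a degree-$d$ PTF is a degree-$d$ PTF. We prove a robust converse.

\begin{theorem}[Distance of Random Minors]\label{thm:minor}
For every $d\ge1$ there is a constant $C$ with the following property. Let $\ell:=2+\log(1/\eps)$ and $k\ge\ell^C$. If $f\colon\pmset^n\to\pmset$ has $\dist_d(f)>\eps$, then $\dist_d(f^\flat)\ge\eps/\ell^C$ with probability at least $9/10$.
\end{theorem}

By Helly's theorem, a function on $\pmset^k$ that is not a degree-$d$ PTF already fails to be one on some $(k+1)^d+1$ points. This gives a dimension-free statement of Helly type.

\begin{corollary}[Small Certificates]
If $f\colon\pmset^n\to\pmset$ has $\dist_d(f)>\eps$, then there is a set of at most $(2+\log(1/\eps))^{O_d(1)}$ points on which no degree-$d$ PTF agrees with $f$.
\end{corollary}

\subsection{Techniques}

Random minors have been used to test and correct low-degree polynomials on the cube \cite{BSS20,ABPSS24}. There one has a code of constant relative distance. PTFs can be arbitrarily close to each other, and the signs do not determine the polynomial, so we argue by linear programming duality.

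\subsubsection{Witnesses and Presentations}

\textbf{Witnesses.} A function $f$ fails to be a degree-$d$ PTF exactly when there is a probability density $\mu$ with $\E[\mu fp]=0$ for all $p$ of degree at most $d$. We call $\mu$ a \emph{witness}. If $\|\mu\|_2\le\poly(1/\eps)$, hypercontractivity shows that on a typical random minor, every such $p$ satisfies
\[
|\E[\mu^\flat f^\flat p]|\le\frac{\polylog(1/\eps)}{\sqrt k}\,\|p\|_2 .
\]
To conclude that $\sign(p)$ makes mistakes, we need $\E[\mu^\flat|p|]$ on the right in place of $\|p\|_2$. These can be very different. For example, $\mu$ may live on a slab where some linear form $v(x)$ is tiny. Then all multiples of $v$ are tiny there too, and they form a space of dimension about $n^{d-1}$.

\textbf{Generators.} In this example the troublesome polynomials have a single cause. We can treat $\mu v$, rescaled to have $L^1$ norm one, as a second witness and apply the same estimate to it. We show that this always works: there are $\polylog(1/\eps)$ \emph{generators} $y_a$ such that every $\mu p$ equals $\sum_a y_aq_a$, for polynomials $q_a$ of the right degrees and of norm at most $\polylog(1/\eps)\cdot\E[\mu|p|]$. Together with a short list of relations, we call this a \emph{presentation}. Kane's diffuse decomposition \cite{Kan17} similarly explains the poor anticoncentration of one Gaussian polynomial by a few others. Here we need to handle all polynomials at once, under a general weight.

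\textbf{Choosing the witness.} The construction needs a witness for which no $\mu p$ is concentrated on a very small set. Since $f$ is $\eps$-far, a witness can avoid any given set of measure $\eps$, but the set to be avoided depends on the witness. We resolve this with Kakutani's fixed point theorem. This step is a change of density, in the tradition of Lewis \cite{Lew78} and Forster \cite{For02}.

\subsubsection{Toeplitz Operators}

The quality of a presentation is governed by the invertibility of one \emph{Toeplitz operator}, which multiplies by a matrix of functions and then truncates the degree. We prove two facts about such operators. First, invertibility in degrees below $j$ implies that only a few singular values are small in degree $j$. This is why few generators suffice. Second, invertibility passes to random minors. This is why the \emph{same} generators work on the minor.

Both facts come from writing the inverse in terms of short products of creation and annihilation operators, with coefficients of bounded Frobenius norm. The induction resembles the Weinberg--van Winter method for many-particle operators \cite[Section XIII.5]{RS78}. Minors approximately respect such products, by a second moment calculation like the one for sketched matrix multiplication \cite{CW13}.

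\subsection{Future Work and Open Problems}

We do not know whether $O(1/\eps)$ queries suffice, even for halfspaces. Our exponent of $\log(1/\eps)$ grows quickly with $d$, and we have made no attempt to control it. It would be interesting to know whether Theorem~\ref{thm:minor} holds with $k=O_d(\log(1/\eps))$, or with only a constant loss in distance. Finally, our proof uses that the polynomials representing a given function form a convex cone. Intersections of halfspaces have no such description, and a near-linear bound for them seems to need another idea.

\section{Structure: Presentations and Spread Witnesses}\label{sec:structure}

This section builds the two objects that the analysis of the tester needs: a short presentation (Theorem~\ref{thm:pres}) and a spread witness (Lemma~\ref{lem:spread}). Neither is computed by the tester.

\subsection{Preliminaries}

\textbf{Notation.} Expectations, inner products and norms $\|\cdot\|_r$ of functions on a cube refer to the uniform distribution. We write $g=\sum_U\widehat g(U)\chi_U$ with $\chi_U(x)=\prod_{i\in U}x_i$. The spaces $V_t$ and $H_t$ are spanned by the $\chi_U$ with $|U|\le t$ and $|U|=t$, respectively, and are zero for $t<0$. The projection of $g$ onto $V_t$ is $g^{\le t}$. For a vector of functions, $\|q\|^2:=\sum_a\|q_a\|_2^2$. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm. On a cube, every PTF is the sign of a polynomial with no zeros, so $\dist_d(f)=\min_{p\in V_d}\Prob[fp\le0]$.

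\textbf{Constants.} The degree $d$ is fixed. The letter $C$ stands for constants that depend only on $d$, not necessarily equal at different occurrences. The parameters $K$, $L$ and $\ell=2+\log(1/\eps)$ are always at least $2$, so a bound such as $K^C$ absorbs constant factors.

\textbf{Hypercontractivity.} We use the following forms \cite[Chapter 9]{OD14}. For $p\in V_t$, $r\ge2$, any function $g$, and $\rho\in[0,1]$,
\begin{equation}\label{eq:hc}
\|p\|_r\le(r-1)^{t/2}\|p\|_2,\qquad \|p\|_2\le e^t\|p\|_1,\qquad
\sum_U\rho^{|U|}\widehat g(U)^2\le\|g\|_{1+\rho}^2 .
\end{equation}

Call $g$ \emph{$K$-moderate} if $\|g\|_1\le K$ and $\|g\|_2\le Ke^K$. For such functions, truncating the degree nearly commutes with taking a random minor. The case $t=0$ below is a variant of the sampling lemma of \cite{ABPSS24}, and a related statement for random hyperplanes appears in \cite{EM22}.

\begin{lemma}\label{lem:fourier}
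Let $g$ be $K$-moderate and $0\le t\le4d$. Then $\|g^{\le t}\|_2\le K^C$. Moreover, for $k\ge K^C$,
\[
\E_{\pi,s}\Big\|(g^\flat)^{\le t}-\sum_{\substack{|U|\le t\\ \pi\text{ injective on }U}}\widehat g(U)\chi_U^\flat\Big\|_2^2\le\frac{K^C}{k}.
\]
\end{lemma}
\begin{proof}
This is a routine calculation, given in Appendix~\ref{app:fourier}.
\end{proof}

\subsection{Toeplitz Operator Lemmas}

\begin{definition}[Toeplitz operator]
A \emph{frame} is a finite set $I$ with an \emph{offset} $o(a)\in\{0,\dots,d\}$ for each $a\in I$. For each \emph{level} $j\in\{0,\dots,d\}$, let $V_j(I):=\bigoplus_{a\in I}V_{j-o(a)}$. An $I\times I$ matrix $m$ of functions defines an operator $\Toe_j(m)$ on $V_j(I)$ by
\[
(\Toe_j(m)q)_a:=\Big(\sum_{b\in I}m_{ab}q_b\Big)^{\le j-o(a)} .
\]
The matrix $m$ is \emph{$K$-moderate} if $|I|\le K$ and all its entries are $K$-moderate.
\end{definition}

Since $\inn{q',\Toe_j(m)q}=\sum_{a,b}\inn{m_{ab}^{\le2d},q'_aq_b}$, Lemma~\ref{lem:fourier} and \eqref{eq:hc} give
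\begin{equation}\label{eq:toe}
\|\Toe_j(m)\|\le K^C\qquad\text{for $K$-moderate $m$.}
\end{equation}
The next two lemmas are the technical core of the paper, and are proved in Section~\ref{sec:toeplitz}. A bound on the norm of an inverse includes the assertion that the inverse exists.

\begin{lemma}[Few small singular values]\label{lem:few}
Let $m$ be $K$-moderate and $j\le d$. Suppose $\|\Toe_i(m)^{-1}\|\le K$ for all $0\le i<j$. Then $V_j(I)$ has a subspace of codimension at most $K^C$ on which $\|v\|\le K^C\|\Toe_j(m)v\|$.
\end{lemma}

\begin{lemma}[Invertibility on minors]\label{lem:transfer}
Let $m$ be $K$-moderate, and suppose $\|\Toe_j(m)^{-1}\|\le K$ for all $0\le j\le d$. Then for every $k\ge K^C$ we have $\|\Toe_d(m^\flat)^{-1}\|\le K^C$ with probability at least $99/100$. Here $m^\flat$ is taken entrywise.
\end{lemma}

\subsection{Presentations}

\begin{definition}[Presentation]
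A \emph{presentation} consists of frames $I\ne\emptyset$ and $J$, functions $y_a$ for $a\in I$ (the \emph{generators}), and vectors $\sigma_b=(\sigma_{ab})_{a\in I}\in V_{o(b)}(I)$ for $b\in J$ (the \emph{relations}), such that $\sum_ay_a\sigma_{ab}=0$ for every $b$. It is \emph{$K$-bounded} if $|I|+|J|\le K$, every $y_a$ is $K$-moderate, and every $\|\sigma_b\|\le K$.

At level $j$, define linear maps $Y$ on $V_j(I)$ and $R\colon V_j(J)\to V_j(I)$ by
\[
Yq:=\sum_ay_aq_a,\qquad Rh:=\sum_b\sigma_bh_b .
\]
The presentation is \emph{$K$-exact at level $j$} if
\begin{equation}\label{eq:exact}
\|q\|\le K\big(\|Yq\|_1+\|R^*q\|\big)\qquad\text{for all }q\in V_j(I).
\end{equation}
\end{definition}

Note that $YR=0$, so $R^*q=0$ whenever $q\perp\ker Y$. Hence $K$-exactness implies that
\begin{equation}\label{eq:preimage}
\text{every }u\in\im Y\text{ can be written as }u=Yq\text{ with }\|q\|\le K\|u\|_1 .
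\end{equation}

The \emph{envelope} of a presentation is $w:=|I|^{-1}\sum_a|y_a|$. Its \emph{matrix}, indexed by the frame $I\sqcup J$, is
\[
M:=\begin{pmatrix}(y_ay_{a'}/w)_{a,a'}&(\sigma_{ab})_{a,b}\\[2pt] (\sigma_{ab})_{a,b}^\top&-\Id\end{pmatrix},
\]
with $0/0:=0$. Exactness amounts to invertibility of $\Toe_j(M)$, in the following sense.

\begin{lemma}\label{lem:equiv}
For a $K$-bounded presentation, $M$ is $K^2$-moderate, and the following hold at each level $j$.
\begin{enumerate}
\item[(a)] $\|R\|\le K^C$, and $\E[(Yq)^2/w]\le K^C\|q\|^2$ for all $q\in V_j(I)$.
\item[(b)] If the presentation is $K$-exact at level $j$, then $\|\Toe_j(M)^{-1}\|\le K^C$.
\item[(c)] If $q\in V_j(I)$ satisfies $\|q\|\le K\|\Toe_j(M)(q,R^*q)\|$, then $\|q\|\le K^C(\|Yq\|_1+\|R^*q\|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix is $K^2$-moderate because $|y_ay_{a'}/w|\le|I|\,|y_{a'}|$. We have
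\[
\Toe_j(M)(q,h)=(Gq+Rh,\ R^*q-h),
\]
where $G$ is the symmetric operator with $\inn{q,Gq}=\E[(Yq)^2/w]$. So (a) follows from \eqref{eq:toe}. Put $\Delta:=G+RR^*$, which is positive semidefinite and has norm at most $K^C$.

For (b), Cauchy--Schwarz gives $\|Yq\|_1^2\le\|w\|_1\inn{q,Gq}$, so \eqref{eq:exact} implies $\Delta\succeq K^{-C}\Id$. The equation $\Toe_j(M)(q,h)=(\alpha,\beta)$ is equivalent to $\Delta q=\alpha+R\beta$ and $h=R^*q-\beta$, and the bound follows.

For (c), normalize $\|q\|=1$. Since $\Toe_j(M)(q,R^*q)=(\Delta q,0)$,
\begin{equation}\label{eq:c}
1\le K^2\|\Delta q\|^2\le K^C\inn{q,\Delta q}=K^C\big(\inn{q,Gq}+\|R^*q\|^2\big).
\end{equation}
Let $F:=Yq/w$ and $Q:=\sum_aq_a^2$, so that $F^2\le|I|^2Q$ pointwise. The function $w$ is $K$-moderate, and $\|Q\|_4\le\sum_a\|q_a\|_8^2\le C$. Hence Lemma~\ref{lem:fourier} gives
\[
\E[wF^4]\le K^4\inn{w^{\le4d},Q^2}\le K^C .
\]
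By H\"older's inequality,
\[
\inn{q,Gq}=\E[wF^2]\le\E[w|F|]^{2/3}\,\E[wF^4]^{1/3}\le K^C\|Yq\|_1^{2/3}.
\]
Together with \eqref{eq:c}, this shows that one of $\|Yq\|_1$ and $\|R^*q\|$ is at least $K^{-C}$.
\end{proof}

For a nonzero function $\varphi\ge0$, we measure how concentrated its polynomial multiples can be by
\[
\Lambda(\varphi):=\sup\big\{\|u\|_2/\|u\|_1:\ 0\ne u\in\varphi V_d\big\}\ \ge1 .
\]

\begin{theorem}[Short presentations]\label{thm:pres}
Let $\varphi\ge0$ be nonzero and $L\ge2+\log\Lambda(\varphi)$. There is an $L^C$-bounded presentation that is $L^C$-exact at all levels $0,\dots,d$, in which $y_a\in\varphi V_{o(a)}$ and $\|y_a\|_1=1$ for all $a$, and one generator is $y_0=\varphi/\|\varphi\|_1$ with offset $0$.
\end{theorem}
\begin{proof}
All generators of this form are $L$-moderate. Because of $y_0$, the image of $Y$ at level $j$ is exactly $\varphi V_j$. Start with $y_0$ and no relations. This presentation is $1$-exact at level $0$.

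Let $1\le j\le d$, and suppose we have a $K$-bounded presentation, with $K\ge L$ and all offsets below $j$, that is $K$-exact at every level below $j$. We will add generators and relations of offset $j$ so that it becomes $K^C$-bounded and $K^C$-exact at level $j$. Such additions do not change $Y$ or $R$ at lower levels, so $d$ rounds prove the theorem. From now on, all maps are at level $j$.

Lemma~\ref{lem:equiv}(b) lets us apply Lemma~\ref{lem:few} to $M$. Let $Z$ consist of those $q\in V_j(I)$ for which $(q,R^*q)$ lies in the resulting subspace. By Lemma~\ref{lem:equiv}(c), there is $D\le K^C$ such that $Z$ has codimension at most $D$ and
\begin{equation}\label{eq:Z}
\|q\|\le D(\|Yq\|_1+\|R^*q\|)\qquad\text{for all }q\in Z.
\end{equation}

\textbf{Adding generators.} Since $YR=0$, the map $Y$ sends $\ker R^*=(\im R)^\perp$ onto $\varphi V_j$. So $W:=Y(Z\cap\ker R^*)$ has codimension at most $D$ in $\varphi V_j$. By \eqref{eq:Z}, each $u'\in W$ has a preimage of norm at most $D\|u'\|_1$.

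Give $\varphi V_j/W$ the quotient of the $L^1$ norm. By Auerbach's lemma, it has a basis of unit vectors whose coordinate functionals have norm one. Lift this basis to at most $D$ functions $y_a\in\varphi V_j$ with $\|y_a\|_1=1$. Add them as generators of offset $j$, and extend the old relations by zeros. Every $u\in\varphi V_j$ is then $u'+\sum c_ay_a$, summed over the new generators, with $|c_a|\le\|u\|_1$, $u'\in W$ and $\|u'\|_1\le(1+D)\|u\|_1$. Thus for the enlarged map $Y$,
\begin{equation}\label{eq:onto}
\text{every }u\in\varphi V_j\text{ has a preimage of norm at most }K^C\|u\|_1 .
\end{equation}

\textbf{Adding relations.} Each new generator adds one dimension to $V_j(I)$, so $Z$ now has codimension at most $2D$. Write $\ker Y$ as the orthogonal sum of $N_1:=Z\cap\ker Y$ and a space $N_2$ of dimension at most $2D$. Add an orthonormal basis of $N_2$ as relations of offset $j$. Call the new relation map $R'$, and keep the name $R$ for the old one. Then $\|R'^*q\|^2$ is $\|R^*q\|^2$ plus the squared norm of the projection of $q$ onto $N_2$.

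Let $r=r_1+r_2\in\ker Y$ with $r_i\in N_i$. Then $\|r_2\|\le\|R'^*r\|$, and \eqref{eq:Z} gives
\[
\|r_1\|\le D\|R^*r_1\|\le D\big(\|R^*r\|+\|R\|\,\|r_2\|\big).
\]
Hence $\|r\|\le K^C\|R'^*r\|$. Finally, by \eqref{eq:onto}, any $q\in V_j(I)$ is $q_0+r$ with $r\in\ker Y$ and $\|q_0\|\le K^C\|Yq\|_1$. Therefore
\[
\|q\|\le\|q_0\|+K^C\big(\|R'^*q\|+\|R'\|\,\|q_0\|\big)\le K^C\big(\|Yq\|_1+\|R'^*q\|\big).\qedhere
\]
\end{proof}

A \emph{density} is a nonnegative function of mean one.

\begin{corollary}\label{cor:envelope}
There is $C_0=C_0(d)$ such that for every strictly positive $\varphi$, some strictly positive density $w$ satisfies
\begin{equation}\label{eq:envelope}
\E[u^2/w]\le(2+\log\Lambda(\varphi))^{C_0}\,\|u\|_1^2\qquad\text{for all }u\in\varphi V_d .
\end{equation}
\end{corollary}
\begin{proof}
Take the envelope of the presentation in Theorem~\ref{thm:pres}, and combine \eqref{eq:preimage} with Lemma~\ref{lem:equiv}(a).
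\end{proof}

\subsection{Spreading Out the Witness}

A \emph{witness} for $f$ is a density $\mu$ with $(\mu f)^{\le d}=0$. We now find one with $\Lambda(\mu)^2$ nearly as small as $1/\eps$. The point is that the right side of \eqref{eq:envelope} depends on $\Lambda$ only through its logarithm.

For the Gaussian application we allow a symmetry group. Let $\Gamma$ be a group of permutations of the coordinates. Say that $f$ is \emph{$(\eps,\Gamma)$-far} if $f$ is $\Gamma$-invariant and $\Prob[fp\le0]>\eps$ for every $\Gamma$-invariant $p\in V_d$. For the trivial group this just says $\dist_d(f)>\eps$.

\begin{lemma}[Spread witness]\label{lem:spread}
If $f$ is $(\eps,\Gamma)$-far, then it has a witness $\mu$ with $\Lambda(\mu)^2\le\ell^C/\eps$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of invariant witnesses and $\mathcal W$ the set of invariant densities. Both are compact and convex.

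Let $B$ be an invariant set of measure at most $\eps$. No $p\in V_d$ has $fp>0$ everywhere outside $B$, since its average over $\Gamma$ would have the same property. By the separating hyperplane theorem, the origin is a convex combination of the vectors $(f(x)\chi_U(x))_{|U|\le d}$ with $x\notin B$. Averaging over $\Gamma$, we get a member of $\mathcal P$ that vanishes on $B$.

\textbf{The fixed point.} Fix $\lambda>0$. For $w\in\mathcal W$ and $\mu\in\mathcal P$, define
\begin{align*}
\mathcal F(w)&:=\{\mu'\in\mathcal P:\ \mu'(x)=0\text{ whenever }w(x)>1/\eps\},\\
\mathcal G(\mu)&:=\{w'\in\mathcal W:\ w'>0\text{ and $w'$ satisfies \eqref{eq:envelope} for }\varphi=\mu+\lambda\}.
\end{align*}
The set $\mathcal F(w)$ is convex, and it is nonempty by Markov's inequality and the previous paragraph. The graph of $\mathcal F$ is closed because the condition $w(x)>1/\eps$ is open.

The set $\mathcal G(\mu)$ is convex because $t\mapsto1/t$ is convex. It is nonempty, since we may average the density of Corollary~\ref{cor:envelope} over $\Gamma$. To see that the graph of $\mathcal G$ is closed, note that $\Lambda(\mu+\lambda)$ is continuous in $\mu$, being the maximum of a jointly continuous function over the unit sphere of $V_d$. Taking $u=\varphi$ in \eqref{eq:envelope} bounds all members of all the sets $\mathcal G(\mu)$ below by one positive number, depending on $n$ and $\lambda$. So \eqref{eq:envelope} passes to limits.

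Kakutani's theorem \cite{Kak41} says that a correspondence from a nonempty compact convex subset of Euclidean space to itself, with closed graph and nonempty convex values, has a fixed point. Applied to $(\mu,w)\mapsto\mathcal F(w)\times\mathcal G(\mu)$, it gives a pair with $\mu\in\mathcal F(w)$ and $w\in\mathcal G(\mu)$.

\textbf{Bounding $\Lambda$.} Write $\Lambda:=\Lambda(\mu+\lambda)$, and let $u=(\mu+\lambda)p$ with $p\in V_d$. At every point, either $w\le1/\eps$ or $u=\lambda p$. Also $\lambda\|p\|_2\le e^d\lambda\|p\|_1\le e^d\|u\|_1$. Hence
\[
\|u\|_2^2\le\frac1\eps\E[u^2/w]+\lambda^2\|p\|_2^2\le\Big(\frac{(2+\log\Lambda)^{C_0}}{\eps}+e^{2d}\Big)\|u\|_1^2 .
\]
That is, $\Lambda^2\le(2+\log\Lambda)^{C_0}/\eps+e^{2d}$. Since $(2+\log\Lambda)^{C_0}\le C\Lambda$, this forces $\Lambda\le C/\eps$. Substituting back gives $\Lambda^2\le\ell^C/\eps$, uniformly in $\lambda$ and $n$.

Now let $\lambda\to0$ along a sequence for which the witnesses converge to some $\mu\in\mathcal P$. For each fixed $p\in V_d$, the limit satisfies $\|\mu p\|_2^2\le(\ell^C/\eps)\|\mu p\|_1^2$.
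\end{proof}

\section{Upper Bound: Tester and Proof of Correctness}

Algorithm~\ref{alg:tester} draws a random minor, samples it, and checks by linear programming whether some PTF fits the sample. The constant $C$ in its first line is the one from Theorem~\ref{thm:minor}.

\begin{algorithm}[ht]
\caption{Degree-$d$ PTF Tester}\label{alg:tester}
\begin{algorithmic}[1]
\Statex \textbf{Input:} $\eps\in(0,1)$ and query access to $f\colon\pmset^n\to\pmset$.
\State Set $k:=\lceil\ell^C\rceil$, $\delta:=\eps/\ell^C$, and $N:=\Theta\big((k+1)^d\,\delta^{-1}\log(2/\delta)\big)$.
\State Draw $\pi\colon[n]\to[k]$ and $s\in\pmset^n$ uniformly.
\State Draw $z^1,\dots,z^N\in\pmset^k$ uniformly and independently, and query each $f^\flat(z^i)$.
\State Output $\Accept$ if some polynomial $p$ of degree at most $d$ has $f^\flat(z^i)p(z^i)\ge1$ for all $i$, and $\Reject$ otherwise.
\end{algorithmic}
\end{algorithm}

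\subsection{YES Case}

\begin{lemma}\label{lem:yes}
If $f$ is a degree-$d$ PTF, then Algorithm~\ref{alg:tester} always accepts.
\end{lemma}
\begin{proof}
After scaling, some $p\in V_d$ has $fp\ge1$ everywhere. Its minor $p^\flat$ has degree at most $d$ and satisfies $f^\flat p^\flat\ge1$.
\end{proof}

\subsection{NO Case}

The following lemma contains Theorem~\ref{thm:minor} as the case of the trivial group.

\begin{lemma}\label{lem:no}
If $f$ is $(\eps,\Gamma)$-far and $k\ge\ell^C$, then $\dist_d(f^\flat)\ge\eps/\ell^C$ with probability at least $9/10$.
\end{lemma}
\begin{proof}
Take the witness $\mu$ of Lemma~\ref{lem:spread}, and apply Theorem~\ref{thm:pres} with $\varphi=\mu$ and $L=C\ell$. The presentation is $\ell^C$-bounded and $\ell^C$-exact at every level. Since $y_a\in\mu V_{o(a)}$, its generators satisfy
\begin{equation}\label{eq:gens}
\|y_a\|_1=1,\qquad\|y_a\|_2^2\le\ell^C/\eps,\qquad(fy_a)^{\le d-o(a)}=0 .
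\end{equation}
Taking minors respects pointwise operations and does not increase degrees. So the functions $y_a^\flat$ and $\sigma_{ab}^\flat$ form a presentation on $\pmset^k$, with envelope $w^\flat$ and matrix $M^\flat$.

\textbf{Good events.} We claim that there is $K\le\ell^C$, independent of $k$, such that for every $k\ge K$ the following hold together with probability at least $9/10$:
\begin{enumerate}
\item The presentation on $\pmset^k$ is $K$-bounded, and $\|w^\flat\|_2^2\le K/\eps$.
\item It is $K$-exact at level $d$.
\item $\sum_a\|(f^\flat y_a^\flat)^{\le d-o(a)}\|_2^2\le K/k$.
\item The function $y_0^\flat$ is not identically zero.
\end{enumerate}
Each point of the minor is uniform in $\pmset^n$, so $\E\|g^\flat\|_r^r=\|g\|_r^r$ for every $g$. The first item therefore follows from Markov's inequality, applied to $\sum_a\|y_a^\flat\|_1$, $\sum_a\|y_a^\flat\|_2^2$ and $\sum_b\|\sigma_b^\flat\|^2$.

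For the second item, Lemma~\ref{lem:equiv}(b) and Lemma~\ref{lem:transfer} give $\|\Toe_d(M^\flat)^{-1}\|\le\ell^C$. We then apply Lemma~\ref{lem:equiv}(c) on $\pmset^k$.

The third item follows from Lemma~\ref{lem:fourier} for the functions $fy_a$, the last part of \eqref{eq:gens}, and Markov's inequality. For the fourth, Lemma~\ref{lem:fourier} with $t=0$ and Markov's inequality show that the mean of $y_0^\flat$ is within $1/2$ of $1$. Each of these six probabilistic estimates fails with probability at most $1/100$.

\textbf{Every polynomial makes mistakes.} Assume the good events, and let $k\ge4K^3$. Let $p$ be a polynomial of degree at most $d$ with no zeros on $\pmset^k$, and let $\mathcal E:=\{f^\flat p<0\}$. By the fourth item, we can scale $p$ so that $u:=y_0^\flat p$ has $\|u\|_1=1$. Since $y_0^\flat$ has offset $0$, the function $u$ is in the image of the level-$d$ generator map. By the second item and \eqref{eq:preimage},
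\[
u=\sum_ay_a^\flat q_a\qquad\text{with }q_a\in V_{d-o(a)}\text{ and }\|q\|\le K .
\]
As $y_0^\flat\ge0$, the third item gives
\[
1-2\E[|u|\mathbf 1_{\mathcal E}]=\E[f^\flat u]=\sum_a\inn{f^\flat y_a^\flat,q_a}\le K\sqrt{K/k}\le\frac12 .
\]
So $\E[|u|\mathbf 1_{\mathcal E}]\ge1/4$. Using Cauchy--Schwarz twice, and Lemma~\ref{lem:equiv}(a),
\[
\frac1{16}\le\E[u^2/w^\flat]\cdot\E[w^\flat\mathbf 1_{\mathcal E}]\le K^C\|w^\flat\|_2\sqrt{\Prob[\mathcal E]}\le K^C\sqrt{\Prob[\mathcal E]/\eps}.
\]
Hence $\Prob[\mathcal E]\ge\eps/\ell^C$ for every such $p$.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm makes $N\le\ell^{O_d(1)}/\eps$ non-adaptive queries and solves a linear program of size $\poly(1/\eps)$. Completeness is Lemma~\ref{lem:yes}.

Suppose $\dist_d(f)>\eps$. By Lemma~\ref{lem:no}, with probability at least $9/10$, every set $\{z:h(z)\ne f^\flat(z)\}$ with $h$ a degree-$d$ PTF has measure at least $\delta$. These sets form a family of VC dimension at most $(k+1)^d$. For a family of VC dimension $D$, a sample of $O(D\delta^{-1}\log(2/\delta))$ independent points meets every member of measure at least $\delta$ with probability at least $99/100$ \cite{BEHW89}. When both events occur, the linear program is infeasible and the algorithm rejects.
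\end{proof}

Theorem~\ref{thm:gauss} follows from Lemma~\ref{lem:no} and the central limit theorem. The details are in Appendix~\ref{app:gauss}.

\section{Toeplitz Operators: Inverses and Minors}\label{sec:toeplitz}

It remains to prove Lemmas~\ref{lem:few} and~\ref{lem:transfer}. We first describe the operators $\Toe_0(m),\dots,\Toe_d(m)$ by a single list of coefficients, and then find such a description for their inverses.

\subsection{Construction}

\textbf{Words.} Let $\partial_i\chi_U:=\chi_{U\setminus\{i\}}$ if $i\in U$, and $\partial_i\chi_U:=0$ otherwise. Multiplication by $x_i$ is $\partial_i+\partial_i^*$. Operators with different indices commute, and
\begin{equation}\label{eq:car}
\partial_i^2=(\partial_i^*)^2=0,\qquad\partial_i\partial_i^*=1-\partial_i^*\partial_i .
\end{equation}
For $S,T\subseteq[n]$, define the \emph{word} $[S,T]:=\prod_{i\in S}\partial_i^*\prod_{i\in T}\partial_i$. In one variable, $1,\partial,\partial^*,\partial^*\partial$ form a basis of all operators. So every operator on functions on the cube is a unique linear combination of words.

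\textbf{Systems.} Fix a frame $I$. A \emph{slot} is a pair $c=(a,r)$ with $a\in I$ and $o(a)\le r\le d$, and we put $o(c):=r$. Placing the degree-$(j-r)$ part of $q_a$ in the slot $(a,r)$ identifies
\[
V_j(I)=\bigoplus_{c}H_{j-o(c)} .
\]

\begin{definition}[System]
A \emph{system} is a matrix $A=(A_{c'c})$ of operators, indexed by slots, in which $A_{c'c}$ uses only words with $|S|-|T|=o(c)-o(c')$. It induces an operator $A^{(j)}$ on $V_j(I)$ at each level $j$. We write $\co A$ for the Euclidean norm of the list of all coefficients of all its entries.
\end{definition}

Systems are closed under matrix products, and $(AB)^{(j)}=A^{(j)}B^{(j)}$.

\begin{definition}[Tame system]
An \emph{atom} is a system $X$ with one nonzero entry and $\co X\le1$, which uses only words with $S\cap T=\emptyset$ and $|S|,|T|\le d$. A system is \emph{$(r,K)$-tame} if it is a finite sum $\sum_t\lambda_tB_t$, where $\sum_t|\lambda_t|\le K$ and each $B_t$ is a product of between $1$ and $r$ atoms.
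\end{definition}

For a matrix $m$ of functions, let $\Toe(m)$ be the system whose entry at the slots $c'=(a',r')$ and $c=(a,r)$ is
\begin{equation}\label{eq:system}
\sum\widehat m_{a'a}(S\cup T)\,[S,T],
\end{equation}
summed over disjoint $S,T$ with $|S|,|T|\le d$ and $|S|-|T|=r-r'$. Multiplication by $\chi_U$ is $\sum_{S\sqcup T=U}[S,T]$, so $\Toe(m)^{(j)}=\Toe_j(m)$ at every level. The entry \eqref{eq:system} has coefficient norm at most $2^d\|m_{a'a}^{\le2d}\|_2$. By Lemma~\ref{lem:fourier}, if $m$ is $K$-moderate then $\Toe(m)$ is $(1,K^C)$-tame, and so is the identity system.

\textbf{Minors of systems.} Define
\[
[S,T]^\flat:=\begin{cases}\chi_{S\triangle T}(s)\,[\pi(S),\pi(T)]&\text{if $\pi$ is injective on }S\cup T,\\0&\text{otherwise.}\end{cases}
\]
Extending linearly and entrywise turns a system $A$ on $\pmset^n$ into a system $A^\flat$ on $\pmset^k$. Note that $\Id^\flat=\Id$.

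We use two claims, whose proofs are postponed to Section~\ref{sec:claims}.

\begin{claim}\label{cl:levels}
Every system satisfies $\|A^{(j)}\|\le2^d\co A$ at every level. Suppose $0\le j\le d+1$ and $A^{(i)}=0$ for all $0\le i<j$. Then each $A_{c'c}$ uses only words with $|T|\ge j-o(c)$, and if $j\le d$ then $\|A^{(j)}\|_F\le\co A$.
\end{claim}

\begin{claim}\label{cl:products}
Let $B$ be a product of $r$ atoms and let $X$ be an atom. For a constant $C_r$ depending only on $d$ and $r$,
\[
\co B\le C_r,\qquad\E\co{B^\flat}^2\le C_r,\qquad\E\co{B^\flat X^\flat-(BX)^\flat}^2\le C_r/k .
\]
\end{claim}

\subsection{Tameness of the Inverse}

\begin{lemma}\label{lem:inverse}
Let $m$ be $K$-moderate, $A:=\Toe(m)$ and $0\le j\le d+1$. Suppose $\|(A^{(i)})^{-1}\|\le K$ for all $0\le i<j$. Then there is a $(C,K^C)$-tame system $B$ with $B^{(i)}=(A^{(i)})^{-1}$ for all $0\le i<j$.
\end{lemma}
\begin{proof}
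We use induction on $j$, starting from $B=0$ for $j=0$. Suppose $B$ works for some $j\le d$, and that also $\|(A^{(j)})^{-1}\|\le K$. The systems $E:=\Id-BA$ and $E':=\Id-AB$ are $(C,K^C)$-tame and vanish at all levels below $j$. By the two claims,
\begin{equation}\label{eq:frob}
\|E^{(j)}\|_F,\ \|E'^{(j)}\|_F\le K^C .
\end{equation}
At level $j$ we have both $A^{-1}=B+EA^{-1}$ and $A^{-1}=B+A^{-1}E'$. Substituting the second identity into the first gives
\[
(A^{(j)})^{-1}=(B+EB)^{(j)}+P,\qquad\text{where }P:=E^{(j)}(A^{(j)})^{-1}E'^{(j)} .
\]
By \eqref{eq:frob}, the sum of the singular values of $P$ is at most $K^C$, and the same holds for each of its blocks. So $P$ is a linear combination, with total weight at most $K^C$, of operators that have a single nonzero block $(c',c)$, equal to $q\mapsto\inn{v,q}v'$ for unit vectors $v\in H_{j-o(c)}$ and $v'\in H_{j-o(c')}$.

Consider one such operator, with $c=(a,r)$. Then $r\le j$, so $c'':=(a,j)$ is a slot. Take the atom with entry $\sum_S\widehat{v'}(S)[S,\emptyset]$ at $(c',c'')$, and multiply it by the atom with entry $\sum_T\widehat v(T)[\emptyset,T]$ at $(c'',c)$. At level $j$ the product is the given operator. At lower levels it vanishes, because all its words have $|T|=j-o(c)$.

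Summing, we get a $(2,K^C)$-tame system $\widetilde P$ that equals $P$ at level $j$ and vanishes below. The system $B+EB+\widetilde P$ is $(C,K^C)$-tame and inverts $A$ at all levels up to $j$. There are at most $d+1$ steps, so the constants depend only on $d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Take $B$ from Lemma~\ref{lem:inverse} and put $E:=\Id-BA$. The two claims give $\|E^{(j)}\|_F\le K^C$ and $\|B^{(j)}\|\le K^C$. So $E^{(j)}$ has at most $K^C$ singular values above $1/2$. On the orthogonal complement of the corresponding right singular vectors,
\[
\|v\|\le\|B^{(j)}A^{(j)}v\|+\|E^{(j)}v\|\le K^C\|\Toe_j(m)v\|+\|v\|/2 .\qedhere
\]
\end{proof}

\subsection{Passing to a Random Minor}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Take $B$ from Lemma~\ref{lem:inverse} with $j=d+1$. By Claim~\ref{cl:levels}, the $(c',c)$ entry of $BA-\Id$ uses only words with $|T|>d-o(c)$. The same is true of its minor, and such words annihilate $H_{d-o(c)}$. So for every $\pi$ and $s$, the system $(BA)^\flat$ is the identity at level $d$.

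Claim~\ref{cl:products} and the triangle inequality give
\[
\E\co{B^\flat}\le K^C,\qquad\E\co{B^\flat A^\flat-(BA)^\flat}\le K^C/\sqrt k .
\]
Next we compare $A^\flat$ with $\Toe(m^\flat)$. When $\pi$ is injective on $U$, the splittings $U=S\sqcup T$ correspond exactly to the splittings of $\pi(U)$. Hence $A^\flat=\Toe(\widetilde m)$, where each entry of $\widetilde m$ is the sum in Lemma~\ref{lem:fourier}, taken with $t=2d$ for the corresponding entry of $m$. That lemma gives
\[
\E\co{\Toe(m^\flat)-A^\flat}\le K^C/\sqrt k .
\]
By Markov's inequality, with probability at least $99/100$ all three quantities are at most $300$ times these bounds. Claim~\ref{cl:levels} then shows that
\[
\|(B^\flat)^{(d)}\|\le K^C\qquad\text{and}\qquad\|(B^\flat)^{(d)}\,\Toe_d(m^\flat)-\Id\|\le K^C/\sqrt k .
\]
Once $k$ is at least a large enough power of $K$, the last bound is at most $1/2$. Then $\Toe_d(m^\flat)$ is invertible, and its inverse has norm at most $2\|(B^\flat)^{(d)}\|$.
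\end{proof}

\subsection{Coefficient Calculations}\label{sec:claims}

\begin{proof}[Proof of Claim~\ref{cl:levels}]
Write $A_{c'c}=\sum\alpha(S,T)[S,T]$. From the definition of a word,
\begin{equation}\label{eq:entries}
\inn{\chi_{U'},A_{c'c}\chi_U}=\sum_{W\subseteq U\cap U'}\alpha(U'\setminus W,\,U\setminus W).
\end{equation}
Let $q,q'\in V_d$. Applying Cauchy--Schwarz first for each fixed $W$, and then to the sum over $W$,
\[
|\inn{q',A_{c'c}q}|\le\co{A_{c'c}}\sum_W\Big(\sum_{U'\supseteq W}\widehat{q'}(U')^2\Big)^{1/2}\Big(\sum_{U\supseteq W}\widehat q(U)^2\Big)^{1/2}\le2^d\co{A_{c'c}}\|q'\|_2\|q\|_2 .
\]
The squared norm of a block matrix is at most the sum of the squared norms of its blocks, which proves the first assertion.

Now suppose $A$ vanishes below level $j$, and take a nonzero coefficient $\alpha(S,T)$ of $A_{c'c}$ with $|T|$ minimal. By \eqref{eq:entries}, it equals $\inn{\chi_S,A_{c'c}\chi_T}$. If $|T|+o(c)<j$, this is a matrix entry of $A$ at level $|T|+o(c)$, a contradiction. So $|T|\ge j-o(c)$. At level $j$, only $W=\emptyset$ can then contribute to \eqref{eq:entries}. The matrix entries of $A^{(j)}$ are thus distinct coefficients of $A$, which gives the Frobenius bound.
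\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:products}]
A product of atoms has at most one nonzero entry, so we may ignore the slots. Let the factors of $B$ be $X_t=\sum\alpha_t(S,T)[S,T]$ for $t\in[r]$. For a sequence $\omega=([S_t,T_t])_{t\le r}$ of their words, put $\alpha(\omega):=\prod_t\alpha_t(S_t,T_t)$. Let $\odd(\omega)$ be the set of indices that lie in an odd number of the sets $S_t\cup T_t$. The \emph{support} of $\omega$ is the union of these sets, and has size at most $2dr$.

Define $P_t:=\sum|\alpha_t(S,T)|\chi_{S\cup T}$. It has degree at most $2d$, and $\|P_t\|_2\le2^d$, because a set of size at most $2d$ has at most $4^d$ splittings. By H\"older's inequality and \eqref{eq:hc},
\begin{equation}\label{eq:pairs}
\sum_{\odd(\omega)=\odd(\omega')}|\alpha(\omega)\alpha(\omega')|=\|P_1\cdots P_r\|_2^2\le\prod_t\|P_t\|_{2r}^2\le C_r .
\end{equation}

By \eqref{eq:car}, a product of an odd number of factors from $\{\partial_i,\partial_i^*\}$ is $0$, $\partial_i$ or $\partial_i^*$. A product of an even number is $0$, $1$, $\partial_i^*\partial_i$ or $1-\partial_i^*\partial_i$. So the product $\Pi(\omega)$ of the words in $\omega$ is a signed sum of at most $2^{2dr}$ words $[S,T]$. Each of them has $S\triangle T=\odd(\omega)$, and $S\cup T$ inside the support of $\omega$.

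We have $B=\sum_\omega\alpha(\omega)\Pi(\omega)$, and terms with different odd sets use different words. So the first bound follows from \eqref{eq:pairs}.

For the second bound, write $\Pi(\omega)^\flat=\chi_{\odd(\omega)}(s)\,e_\pi(\omega)$, where $e_\pi(\omega)$ does not depend on $s$ and has coefficient norm at most $C_r$. Averaging over $s$ removes all pairs with different odd sets, leaving
\begin{equation}\label{eq:second}
\E\Big\|\sum_\omega\alpha(\omega)\chi_{\odd(\omega)}(s)\,e_\pi(\omega)\Big\|_{\mathrm{co}}^2\le C_r\sum_{\odd(\omega)=\odd(\omega')}|\alpha(\omega)\alpha(\omega')|\cdot\Prob_\pi[e_\pi(\omega)\ne0].
\end{equation}
This is at most $C_r$ by \eqref{eq:pairs}.

For the third bound, use sequences of $r+1$ words, the last one coming from $X$. The difference $B^\flat X^\flat-(BX)^\flat$ again has the form on the left of \eqref{eq:second}, with new operators $e_\pi(\omega)$ of coefficient norm at most $C_r$. If $\pi$ is injective on the support of $\omega$, then apart from the sign, taking minors only renames the indices of $\omega$. Renaming respects products, so $e_\pi(\omega)=0$. Thus $\Prob_\pi[e_\pi(\omega)\ne0]\le(2d(r+1))^2/k$, and \eqref{eq:second} gives the bound.
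\end{proof}

\begin{thebibliography}{MORS10b}\small

\bibitem[ABPSS24]{ABPSS24} P.~Amireddy, A.~R.~Behera, M.~Paraashar, S.~Srinivasan and M.~Sudan. Local correction of linear functions over the Boolean cube. In \emph{STOC}, 2024.

\bibitem[BEHW89]{BEHW89} A.~Blumer, A.~Ehrenfeucht, D.~Haussler and M.~Warmuth. Learnability and the Vapnik--Chervonenkis dimension. \emph{J.~ACM}, 36(4), 1989.

\bibitem[BFH21]{BFH21} E.~Blais, R.~Ferreira Pinto Jr.\ and N.~Harms. VC dimension and distribution-free sample-based testing. In \emph{STOC}, 2021.

\bibitem[BG22]{BG22} N.~Bshouty and O.~Goldreich. On properties that are non-trivial to test. \emph{ECCC}, 2022.

\bibitem[BH26]{BH26} N.~Bshouty and G.~Haddad. Classes testable with $O(1/\epsilon)$ queries for $\epsilon$ below an $n$-independent threshold. arXiv:2604.05615, 2026.

\bibitem[BSS20]{BSS20} M.~Bafna, S.~Srinivasan and M.~Sudan. Local decoding and testing of polynomials over grids. \emph{Random Structures \& Algorithms}, 57(3), 2020.

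\bibitem[CW13]{CW13} K.~Clarkson and D.~Woodruff. Low rank approximation and regression in input sparsity time. In \emph{STOC}, 2013.

\bibitem[DK19]{DK19} I.~Diakonikolas and D.~Kane. Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications). In \emph{STOC}, 2019.

\bibitem[DLM$^+$07]{DLM07} I.~Diakonikolas, H.~Lee, K.~Matulef, K.~Onak, R.~Rubinfeld, R.~Servedio and A.~Wan. Testing for concise representations. In \emph{FOCS}, 2007.

\bibitem[DMN21]{DMN21} A.~De, E.~Mossel and J.~Neeman. Robust testing of low dimensional functions. In \emph{STOC}, 2021.

\bibitem[EM22]{EM22} R.~Eldan and D.~Moshkovitz. Reduction from non-unique games to Boolean unique games. In \emph{ITCS}, 2022.

\bibitem[Fis24]{Fis24} E.~Fischer. A basic lower bound for property testing. arXiv:2403.04999, 2024.

\bibitem[For02]{For02} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J.~Comput.\ Syst.\ Sci.}, 65(4), 2002.

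\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser and D.~Ron. Property testing and its connection to learning and approximation. \emph{J.~ACM}, 45(4), 1998.

\bibitem[Kak41]{Kak41} S.~Kakutani. A generalization of Brouwer's fixed point theorem. \emph{Duke Math.\ J.}, 8(3), 1941.

\bibitem[Kan17]{Kan17} D.~Kane. A structure theorem for poorly anticoncentrated polynomials of Gaussians and applications to the study of polynomial threshold functions. \emph{Ann.\ Probab.}, 45(3), 2017.

\bibitem[Lew78]{Lew78} D.~R.~Lewis. Finite dimensional subspaces of $L_p$. \emph{Studia Math.}, 63, 1978.

\bibitem[MN15]{MN15} E.~Mossel and J.~Neeman. Robust optimality of Gaussian noise stability. \emph{J.~Eur.\ Math.\ Soc.}, 17(2), 2015.

\bibitem[MORS10]{MORS10} K.~Matulef, R.~O'Donnell, R.~Rubinfeld and R.~Servedio. Testing halfspaces. \emph{SIAM J.~Comput.}, 39(5):2004--2047, 2010.

\bibitem[MORS10b]{MORS10b} K.~Matulef, R.~O'Donnell, R.~Rubinfeld and R.~Servedio. Testing (subclasses of) halfspaces. In \emph{Property Testing}, LNCS 6390, pages 334--340, 2010.

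\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[RS78]{RS78} M.~Reed and B.~Simon. \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}. Academic Press, 1978.

\end{thebibliography}

\appendix

\section{Fourier Coefficients of a Random Minor}\label{app:fourier}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
Dividing by $K$, we may assume $\|g\|_1\le1$ and $\|g\|_2\le e^K$. Put $\rho:=1/K$ and $\theta:=2\rho/(1+\rho)$. H\"older's inequality gives $\|g\|_{1+\rho}\le\|g\|_1^{1-\theta}\|g\|_2^\theta\le e^2$, so by \eqref{eq:hc},
\begin{equation}\label{eq:level}
\sum_UK^{-|U|}\widehat g(U)^2\le e^4 .
\end{equation}
This proves the first assertion.

We have $\chi_U^\flat=\chi_U(s)\chi_{U^\pi}$, where $U^\pi$ is the set of elements of $[k]$ with an odd number of preimages in $U$. Averaging over $s$ shows that the expectation in the lemma equals
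\[
\sum_{|U|\le t}\widehat g(U)^2\,\Prob[\pi\text{ is not injective on }U]+\sum_{|U|>t}\widehat g(U)^2\,\Prob[|U^\pi|\le t].
\]
The first sum is at most $K^C/k$.

For the second sum, reveal $\pi$ on the elements of $U$ one at a time. This builds $U^\pi$ from the empty set, with each step toggling a uniform element of $[k]$. Let $t<r\le|U|$ and $b:=\lceil(r-t)/2\rceil$. If $|U^\pi|\le t$, then the set has size at most $2r$ throughout the last $r$ steps, and at least $b$ of these steps are deletions. Given the past, a step is a deletion from a set of size at most $2r$ with probability at most $2r/k$. A union bound over the choice of $b$ steps gives
\[
\Prob[|U^\pi|\le t]\le(2r^2/k)^b .
\]
Let $r_0:=t+2\lceil K\rceil+2$, and assume $k\ge4K^2r_0^2$. If $t<|U|\le r_0$, take $r=|U|$. Then
\[
K^{|U|}\,\Prob[|U^\pi|\le t]\le K^t(2K^2r_0^2/k)^b\le K^C/k,
\]
so by \eqref{eq:level} these sets contribute at most $K^C/k$. If $|U|>r_0$, take $r=r_0$. Since $2r_0^2/k\le1/8<e^{-2}$, the probability is at most $e^{-2K}\cdot2r_0^2/k$. As $\|g\|_2^2\le e^{2K}$, these sets contribute at most $2r_0^2/k$.
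\end{proof}

\section{Reduction from Gaussian Space to the Cube}\label{app:gauss}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Let $G$ be an $n\times k$ matrix with independent $\mathcal N(0,1/k)$ entries. Run Algorithm~\ref{alg:tester} with $f_G(z):=f(Gz)$ in place of $f^\flat$, taking the constant $C$ from Lemma~\ref{lem:no}. If $f$ is a degree-$d$ PTF, so is $f_G$. It therefore suffices to show that
\begin{equation}\label{eq:gauss}
\dist_d(f)>\eps\quad\Longrightarrow\quad\Prob_G[\dist_d(f_G)\ge\delta]\ge9/10 .
\end{equation}

Suppose first that $f$ is continuous almost everywhere. For $x\in\pmset^{n\times r}$, let $\xi_r(x)\in\R^n$ be the vector of row sums divided by $\sqrt r$, and put $F_r:=f\circ\xi_r$. Let $\Gamma$ consist of the permutations within rows. By the usual symmetrization argument, every $\Gamma$-invariant polynomial of degree at most $d$ is a polynomial of degree at most $d$ in $\xi_r$.

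We claim that $F_r$ is $(\eps,\Gamma)$-far for all large $r$. Otherwise, for infinitely many $r$ there is a nonzero polynomial $p_r$ on $\R^n$, of degree at most $d$, with $\Prob[f(\xi_r)p_r(\xi_r)\le0]\le\eps$. Normalize the coefficient vectors and pass to a subsequence with $p_r\to p\ne0$. By the central limit theorem, $f(\xi_r)p_r(\xi_r)$ converges in distribution to $f(\xi)p(\xi)$, where $\xi\sim\mathcal N(0,I_n)$. Hence $\Prob[f(\xi)p(\xi)<0]\le\eps$. Since $p(\xi)\ne0$ almost surely, this contradicts $\dist_d(f)>\eps$.

So Lemma~\ref{lem:no} applies to $F_r$. Its random minor is $z\mapsto f(G_rz)$, where
\[
(G_r)_{ib}=r^{-1/2}\sum_{t:\,\pi(i,t)=b}s_{it}.
\]
The matrix $G_r$ converges in distribution to $G$. Each $Gz$ is a standard Gaussian vector, so $f$ is almost surely continuous at all $2^k$ points $Gz$. Hence the truth table of $F_r^\flat$ converges in distribution to that of $f_G$. There are finitely many truth tables, so \eqref{eq:gauss} follows.

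Now let $f$ be Borel. For every $\tau>0$ there is a function $f'$ within distance $\tau$ of $f$ whose positive set is a finite union of boxes. For small $\tau$ we still have $\dist_d(f')>\eps$, and $f'_G=f_G$ except with probability $2^k\tau$. Letting $\tau\to0$ proves \eqref{eq:gauss}.
\end{proof}

\end{document}
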